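\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\swapnumbers
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\interior}{\operatorname{int}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{result}[thm]{Result}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\begin{document}

\begin{frontmatter}
\title{Closed orientable Lorentzian four-manifolds admit geodesically complete metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every closed orientable $4$-manifold with Euler characteristic zero carries a smooth, time-orientable, geodesically complete Lorentzian metric. For closed orientable $4$-manifolds this answers the question, recorded by M\"uller and Nardmann, whether a manifold which admits a Lorentzian metric admits a complete one. As a corollary, every closed connected orientable $4$-manifold is a connected summand of a closed geodesically complete spacetime. The metrics are assembled from pieces which cannot turn back an ascending light ray. The pieces are matched using round handle decompositions and Eliashberg's classification of overtwisted contact structures.
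\end{abstract}
\end{frontmatter}

\section{Introduction}

All manifolds and metrics are smooth, Lorentzian metrics have signature $(-,+,\dots,+)$, and geodesics are affinely parametrized.

\begin{defin}[complete metric]
A Lorentzian metric is \textit{geodesically complete}, or just \textit{complete}, if each of its maximal geodesics, whether timelike, null or spacelike, is defined on all of $\R$.
\end{defin}

A closed connected manifold admits a Lorentzian metric exactly when its Euler characteristic vanishes. Such a metric need not be complete, as the Clifton--Pohl torus shows, and its conformal class need not contain a complete metric \cite[Example~3.9]{MN}. In the remark following that example, M\"uller and Nardmann list the next question as open.

\begin{question}[\cite{MN}]\label{quest:main}
Does every manifold which admits a Lorentzian metric admit a complete one?
\end{question}

Several geometric hypotheses are known to make a closed Lorentzian manifold complete. They include homogeneity (Marsden \cite{Marsden}), constant curvature (Carri\`ere \cite{Carriere}, Klingler \cite{Klingler}), a timelike conformal Killing field (Romero and S\'anchez \cite{RS}), and a parallel null vector field (Leistner and Schliebner \cite{LS} for pp-waves, Mehidi and Zeghib \cite{MZ} in general). See \cite{Allout} for recent work on the locally symmetric case and \cite[Section~9.3]{BM} for related problems. Each of these hypotheses imposes a special structure on the whole manifold, which need not be available.

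\begin{example}
The manifold $K3\,\#\,12(S^1\times S^3)$ has Euler characteristic $0$ and signature $-16$. None of its Lorentzian metrics has a timelike conformal Killing field. Such a field would be a nowhere vanishing Killing field of a Riemannian metric. There would then be a circle action without fixed points, and the signature would vanish.
\end{example}

We answer Question~\ref{quest:main} for all closed orientable manifolds of dimension four.

\begin{result}[Theorem~\ref{thm:main}]
Every closed connected orientable $4$-manifold $M$ with $\chi(M)=0$ admits a time-orientable, geodesically complete Lorentzian metric.
\end{result}

\begin{result}[Corollary~\ref{cor:summand}]
Every closed connected orientable $4$-manifold is a connected summand of a closed geodesically complete spacetime. Every finitely presented group is a free factor of the fundamental group of such a spacetime.
\end{result}

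On a closed manifold the velocity of an incomplete geodesic blows up, so its direction becomes almost null. We cut $M$ into partially ordered pieces and arrange that an almost null geodesic which has once passed to a higher piece never passes to a lower one. An incomplete geodesic is then eventually confined to one piece, and within that piece to a region with enough symmetry to control its velocity. The two main constructions are a metric on $T^2\times D^2$ which captures every incoming light ray without making it incomplete, and a metric near a saddle torus which sends no ascending light ray back down.

\begin{rem}
Several ideas come from elsewhere. Vogel \cite{Vogel} combined Asimov's round handles \cite{Asimov} with overtwisted contact structures on their boundaries to construct Engel structures. Adachi \cite{Adachi} realized Lutz twists by contact round surgeries, and Lemma~\ref{lem:otsink} is a relative of that construction. The estimates in Proposition~\ref{prop:saddle} are a form of the guiding centre approximation for charged particles \cite{Northrop}. The surgery and parity argument in Lemma~\ref{lem:eta} parallels Gompf's count of the zero circles of a near-symplectic form, see \cite[Theorem~1.8]{Perutz}.
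\end{rem}

Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:blocks} reduces the problem to cutting $M$ into what we call admissible pieces, and Section~\ref{sec:pieces} constructs three kinds of such pieces. In Section~\ref{sec:top} we cut $M$ and prove Theorem~\ref{thm:main}. We do not treat non-orientable manifolds, open manifolds or other dimensions.

\section{Preliminaries}\label{sec:prelim}

The norm $|\cdot|$ of a vector or covector refers to an auxiliary Riemannian metric. For a geodesic $\gamma(s)$ we write $P=g(\gamma',\cdot)$, and we denote the constant $g(\gamma',\gamma')$ by $m$. The pair $(\gamma,P)$ solves Hamilton's equations for $\frac12g^{-1}(P,P)$. In particular, for every vector field $Z$,
\begin{equation}\label{eq:momentum}
P(Z)'=-\tfrac12(\mathcal L_Zg^{-1})(P,P).
\end{equation}
A nonconstant geodesic segment is \textit{$\delta$-null} if $|m|\le\delta|\gamma'|^2$ along it.

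\begin{lem}\label{lem:blowup}
Let $\gamma$ be a geodesic defined on $[0,b)$, $b<\infty$, in a compact Lorentzian manifold, possibly with boundary. If $|\gamma'|$ is unbounded, then $|\gamma'(s)|\ge c/(b-s)$ for some $c>0$. Hence $\gamma$ is eventually $\delta$-null for every $\delta>0$.
\end{lem}
\begin{proof}
The geodesic equation is quadratic in $\gamma'$, so $1/|\gamma'|$ is Lipschitz. Its limit at $b$ must be $0$.
\end{proof}

Plane fields are always cooriented, and a homotopy of plane fields is a homotopy of nowhere vanishing defining forms. A contact structure $\ker\alpha$ on an oriented $3$-manifold is \textit{positive} if $\alpha\wedge d\alpha>0$. It is overtwisted if some Legendrian curve bounds an embedded disc which induces its contact framing. We refer to \cite{Geiges} for background.

\begin{thm}[Lutz, Martinet, Eliashberg]\label{thm:eliashberg}
Let $N$ be a closed oriented $3$-manifold.
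\begin{itemize}
\item[(i)] Let $A\subset N$ be a closed surface. A plane field which is a positive contact structure near $A$ is homotopic, relative to a neighborhood of $A$, to a positive contact structure which is overtwisted on each component of $N\setminus A$.
\item[(ii)] If $N$ is connected, then two positive overtwisted contact structures which are homotopic as plane fields are isotopic.
\end{itemize}
\end{thm}
See \cite{Eliashberg} and \cite[Theorems~1.1 and~1.2]{BEM}.

We use angles $\theta_1,\theta_2\in\R/2\pi\mathbb Z$ on $T^2$, with coordinate fields $\partial_1,\partial_2$.

\begin{rem}\label{rem:invariant}
A $T^2$-invariant contact structure on $T^2\times I$ is defined by a form
\begin{equation}\label{eq:invariant}
\cos a(z)\,d\theta_1+\sin a(z)\,d\theta_2+b(z)\,dz
\end{equation}
with $a'\neq0$. We call $a:I\to\R$ its \textit{angle}. If the functions $a,b$ of two such structures agree near $\partial I$, then the structures are isotopic relative to the boundary, by linear interpolation and Gray stability. In the same way, two invariant contact structures on $T^2\times S^1$ with the same total angle are isotopic.

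Any two forms \eqref{eq:invariant} which agree near the boundary, contact or not, are homotopic relative to the boundary. Indeed, add a large multiple of $dz$ in the interior and then interpolate linearly. Finally, if $T^2\times\{z\}$ bounds a solid torus and its linear meridians are Legendrian, then the ambient contact structure is overtwisted.
\end{rem}

We also need the following facts on a closed connected oriented $4$-manifold $X$ with signature $\sigma(X)$, for which see \cite{GS}. One has $\chi(X)\equiv\sigma(X)\bmod 2$. The class $w_2(X)$ has integral lifts, and each lift $c$ satisfies $c^2\equiv\sigma(X)\bmod 8$. By Wu's theorem, a lift $c$ is the first Chern class of an almost complex structure inducing the orientation if and only if
\begin{equation}\label{eq:wu}
c^2=2\chi(X)+3\sigma(X).
\end{equation}

\section{Manifolds made of admissible pieces admit complete metrics}\label{sec:blocks}

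A \textit{piece} is a compact $4$-manifold $B$ whose boundary components are divided into a lower boundary $\partial_-B$ and an upper boundary $\partial_+B$. Either may be empty. \textit{Upward} means inward along $\partial_-B$ and outward along $\partial_+B$.

Suppose that $B$ has a Lorentzian metric with timelike boundary. In Gaussian coordinates near $\partial B$ the metric is $dt^2+h_t$, where $h_t$ is Lorentzian and $t$ increases upward. Along geodesics,
\begin{equation}\label{eq:normal}
t''=\tfrac12(\partial_th_t)(\gamma',\gamma').
\end{equation}

\begin{defin}[block]
A \textit{block} is a piece $B$ with a time-oriented Lorentzian metric, with timelike boundary, such that:
\begin{itemize}
\item[(B1)] along $\partial B$, the form $\partial_th_t$ is positive on nonzero $h_t$-null vectors;
\item[(B2)] for some $\delta>0$, no $\delta$-null geodesic segment in $B$ both starts and ends on $\partial_-B$;
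\item[(B3)] every geodesic $[0,b)\to B$ with $b<\infty$ has bounded velocity.
\end{itemize}
\end{defin}

\begin{lem}\label{lem:stack}
Let a closed Lorentzian $4$-manifold be cut along disjoint closed connected hypersurfaces into blocks $B_1,\dots,B_l$. Suppose that each hypersurface lies in $\partial_+B_i\cap\partial_-B_j$ for some $i<j$. Then the metric is complete.
\end{lem}
\begin{proof}
Let $\gamma$ be a geodesic on $[0,b)$, $b<\infty$, which does not extend to $b$. Its velocity is unbounded, so by Lemma~\ref{lem:blowup} we may assume that it is $\delta$-null with $\delta$ as small as we like. By (B1), \eqref{eq:normal} and compactness, $t''>0$ wherever $\gamma$ is tangent to one of the hypersurfaces. Thus $\gamma$ changes blocks only by transverse crossings.

After an upward crossing, (B2) shows that the next crossing is again upward. So the index of the block containing $\gamma$ first decreases and then increases. Hence $\gamma$ eventually stays in one block, which contradicts (B3).
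\end{proof}

\begin{lem}\label{lem:collar}
Let $N$ be a component of the upper boundary of one block and of the lower boundary of another, with induced metrics $h^-$ and $h^+$ respectively. Suppose that a plane field $\xi$ on $N$ is spacelike for both and is cooriented by both time orientations. If $h^+-ch^-$ is positive definite for some $c>0$, then there is a block $N\times[0,1]$ which joins the two metrics smoothly and matches their time orientations.
\end{lem}
\begin{proof}
Extend the two Gaussian families to families $h^-_t$ near $t=0$ and $h^+_t$ near $t=1$. By Finsler's lemma, a quadratic form which is positive on the nonzero null vectors of a form $h$ becomes positive definite after adding a suitable multiple of $h$. The suitable multiples form a convex set. So there are smooth functions $a_\pm$ on $N$ such that
\[
k^-_t=c\,e^{a_-t}h^-_t,\qquad k^+_t=e^{a_+(t-1)}h_t^+
\]
have positive definite $t$-derivatives near $t=0$ and $t=1$ respectively.

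Since $k_1^+-k_0^-$ is positive definite, these germs extend to a family $k_t$, $t\in[0,1]$, with $\partial_tk_t$ positive definite. To obtain $\partial_tk_t$, cut off the two given derivatives very close to the endpoints, and add the missing positive definite increment times a bump function of integral one. As $k_0\le k_t\le k_1$, each $k_t$ is positive on $\xi$ and has a negative direction. It is therefore Lorentzian and time-oriented by $\xi$. Put $h_t=Fk_t$, with a positive function $F$ on $N\times[0,1]$ chosen so that $h_t=h_t^\pm$ near the ends. Then $\partial_th_t$ is positive on nonzero null vectors for every $t$. In particular $dt^2+h_t$ satisfies (B1).

By \eqref{eq:normal} and compactness there are $\delta,c_1,C>0$ with $t''+C(t')^2\ge c_1|\gamma'|^2$ along $\delta$-null geodesics. Hence $(e^{Ct})''\ge c_2|\gamma'|^2$ with $c_2>0$, and (B2) follows by convexity. If (B3) failed, Lemma~\ref{lem:blowup} would give $(e^{Ct})''\ge c_3(b-s)^{-2}$ near $b$. This is impossible for a bounded function.
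\end{proof}

\begin{defin}[admissible piece]\label{def:admissible}
A piece $B$ with plane fields $\xi_\pm$ on $\partial_\pm B$ is \textit{admissible} if for all small $\eps>0$ it has a block metric $g_\eps$ such that:
\begin{itemize}
\item the fields $\xi_\pm$ are spacelike and cooriented by the time orientation;
\item the metric induced on $\partial_+B$ is $k-\eps^{-2}\alpha^2$, where the symmetric tensor $k$ and the defining form $\alpha$ of $\xi_+$ do not depend on $\eps$.
\end{itemize}
\end{defin}

Isotopies of $\partial B$ extend over $B$, so admissibility depends only on the isotopy classes of $\xi_\pm$.

\begin{prop}\label{prop:assembly}
Let a closed $4$-manifold $M$ be cut along disjoint closed connected hypersurfaces into admissible pieces $B_1,\dots,B_l$. Suppose that each hypersurface lies in $\partial_+B_i\cap\partial_-B_j$ for some $i<j$, and that its two plane fields are isotopic. Then $M$ admits a time-orientable complete Lorentzian metric.
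\end{prop}
\begin{proof}
We may assume that the plane fields agree. Choose block metrics on $B_l,B_{l-1},\dots,B_1$ in this order. When $B_i$ is reached, the higher pieces already induce a metric $h^+$ on $\partial_+B_i$, and it is positive on $\xi_+=\ker\alpha$. Choose $c>0$ so that $h^+-ck$ is positive on $\xi_+$. For small $\eps$ the form
\[
h^+-c(k-\eps^{-2}\alpha^2)=(h^+-ck)+c\eps^{-2}\alpha^2
\]
is positive definite. Give $B_i$ the metric $g_\eps$, and insert the collars of Lemma~\ref{lem:collar} along $\partial_+B_i$. This does not change the diffeomorphism type. The resulting metric on $M$ is time-oriented, and it is complete by Lemma~\ref{lem:stack}.
\end{proof}

\section{Sinks, sources and saddles are admissible}\label{sec:pieces}

We construct pieces without upper boundary (sinks), pieces without lower boundary (sources), and cobordisms containing one critical torus (saddles). The work lies in verifying (B2) for sinks and saddles.

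\subsection{Sinks}

Let $\vartheta$ be the polar angle on $D^2$. We call a Lorentzian metric on $T^2\times\partial D^2$ \textit{helical} if it has constant coefficients in the coframe
\[
\cos\vartheta\,d\theta_1+\sin\vartheta\,d\theta_2,\qquad-\sin\vartheta\,d\theta_1+\cos\vartheta\,d\theta_2,\qquad d\vartheta.
\]
The components of $P$ in this coframe are denoted by $u,w,\ell$. Helical metrics are locally left-invariant metrics on the group of Euclidean motions of the plane. The next lemma rests on the linear bound which makes such metrics complete, compare \cite{BrM}.

\begin{lem}\label{lem:core}
A metric $dt^2+h_t$ on a closed collar of $\partial(T^2\times D^2)$, with every $h_t$ helical, extends to a time-orientable $T^2$-invariant Lorentzian metric on $T^2\times D^2$ with the following property. Along any geodesic segment, $|P|$ is bounded in terms of upper bounds for its initial value and for the length of the parameter interval.
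\end{lem}
\begin{proof}
Let $t$ increase inward. The space of Lorentzian forms on $\R^3$ is connected. So we can continue $h_t$ through helical metrics to $d\theta_1^2+d\theta_2^2-d\vartheta^2$, and then through metrics with constant coefficients in $d\theta_1,d\theta_2,d\vartheta$ to
\[
-d\theta_1^2+d\theta_2^2+(t_0-t)^2d\vartheta^2 .
\]
This closes up to a flat metric near $T^2\times\{0\}$. That torus is a deformation retract, so the whole metric is time-orientable.

The momenta $P(\partial_1),P(\partial_2)$ are conserved, and hence so is $u^2+w^2$. In the helical region $\partial_\vartheta u=w$ and $\partial_\vartheta w=-u$. Thus $\ell'=-\frac12\partial_\vartheta g^{-1}(P,P)$ is a quadratic form in $u,w,\ell$ without an $\ell^2$ term. Elsewhere $\ell$ is conserved. Gronwall's inequality bounds $\ell$, and the equation $g^{-1}(P,P)=m$ bounds the remaining component of $P$. Near $T^2\times\{0\}$ that equation bounds $P$ directly in terms of $m$ and $P(\partial_1)$.
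\end{proof}

\begin{prop}\label{prop:sink}
The piece $T^2\times D^2$, with its whole boundary as lower boundary, is admissible for the contact structure
\[
\xi_*=\ker(\cos\vartheta\,d\theta_1+\sin\vartheta\,d\theta_2+d\vartheta).
\]
\end{prop}
\begin{proof}
Let $S\ge2$ be large. Put $f_0(\tau)=\frac14e^{1-1/\tau}$ for $\tau>0$ and $f_0(\tau)=0$ otherwise. For $|t|\le S+1$ put $f(t)=f_0(|t|-S)$. Then $0\le f\le\frac14$ and $tf'\ge2f$.

Take a collar with coordinate $t\in[-S-1,S+1]$, the boundary being $t=-S-1$. Writing $p=P(\partial_t)$, define
\[
g^{-1}(P,P)=p^2+u^2+w^2-2\ell u+f(t)\ell^2 .
\]
The levels of $t$ are Lorentzian because $f<1$, and they are helical. Extend the metric by Lemma~\ref{lem:core}, which gives (B3). On the boundary the covector $(u,w,\ell)=(1,0,1)$ has square $-\frac34$. So $\xi_*$ is spacelike, and we use it to fix the time orientation. We have $t''=-\frac12f'\ell^2$, where $f'<0$ at the boundary and $\ell\ne0$ for nonzero null covectors. This gives (B1).

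For (B2), let $\gamma$ be a $\delta$-null geodesic starting on the boundary, so that $p\ge0$ initially. If $\delta$ is small, we can rescale its parameter so that $u^2+w^2=1$ and $\mu\coloneqq1-m\in[\frac12,\frac32]$. In the collar,
\begin{equation}\label{eq:constraint}
p^2+f\ell^2+\mu=2\ell u .
\end{equation}
Thus $\ell u>0$. The isometry $(\theta_1,\vartheta)\mapsto(-\theta_1,-\vartheta)$ of the collar reverses $\ell$ and $u$, so we may assume that both are positive. Write $(u,w)=(\cos\psi,\sin\psi)$ with $|\psi|<\pi/2$. Hamilton's equations give
\begin{equation}\label{eq:sinkode}
t'=p,\qquad p'=-\tfrac12f'\ell^2,\qquad \ell'=\ell\sin\psi,\qquad\psi'=\cos\psi-f\ell .
\end{equation}

\textit{The geodesic reaches $t=0$ with $\ell$ large.} By \eqref{eq:constraint} the initial values of $(p,\ell,\psi,\mu)$ range over a compact set. Solutions do not blow up, because $|\ell'|\le\ell$, and $p'>0$ while $t<-S$. So each solution reaches $t=-S$ with $p>0$. By continuous dependence the arrival values range over a compact subset of $\{p>0,\ \ell>0,\ |\psi|<\pi/2\}$. This set does not depend on $S$.

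For $|t|\le S$ the momentum $p$ is constant and $\psi'=\cos\psi$. After a uniformly bounded time we therefore have $\psi\ge\pi/3$ and $\ell'\ge\ell/2$, whereas reaching $t=0$ takes time at least $cS$. So for large $S$ the geodesic reaches $t=0$ with
\[
\psi\ge\pi/3,\qquad \ell=\ell_0\ge c\,e^{cS},
\]
where $c>0$ does not depend on $S$ or $\gamma$. Fix $S$ so large that always $\ell_0>8$ and $\kappa\coloneqq(S+1)/\sqrt{2\ell_0}<\pi/30$.

\textit{From then on it is trapped.} Let $s=0$ be the time of arrival at $t=0$. While $\gamma$ is in the collar, \eqref{eq:constraint} and \eqref{eq:sinkode} give
\begin{equation}\label{eq:virial}
\Big(\psi-\frac{tp}{2\ell}\Big)'=\frac{\mu}{2\ell}+\frac{(tf'-2f)\ell}{4}+\frac{tp}{2\ell}\sin\psi\ \ge\ -\frac{|tp|}{2\ell}.
\end{equation}
As long as $\psi\ge\pi/6$ we have $\ell\ge\ell_0e^{s/2}$. Since $p^2\le2\ell$, this implies $|tp|/2\ell\le\kappa e^{-s/4}$. Integrating \eqref{eq:virial} then gives $\psi\ge\pi/3-5\kappa>\pi/6$.

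Hence $\psi>\pi/6$ and $\ell>8$ for as long as $\gamma$ stays in the collar. By \eqref{eq:constraint}, $f\le2/\ell<\frac14$ during this time. So $\gamma$ never again reaches either end of the collar, and (B2) holds.
\end{proof}

\subsection{Sources}

\begin{prop}\label{prop:source}
Let $Y$ be an orientable $3$-dimensional handlebody, and let $\theta_1$ be the angle on $S^1$. For either orientation of $S^1\times\partial Y$ there is a positive overtwisted contact structure on it, homotopic to $\ker d\theta_1$, for which $S^1\times Y$ is admissible with its whole boundary as upper boundary.
\end{prop}
\begin{proof}
Orient $\partial Y$ so that $S^1\times\partial Y$ has the given orientation. Choose an annulus $A\subset\partial Y$ with positive coordinates $(z,\theta_2)\in[0,1]\times S^1$, such that $\{z=0\}$ bounds a disc outside $A$. On $S^1\times A$ let
\[
\alpha=\cos a\,d\theta_1+\sin a\,d\theta_2,\qquad a=\tfrac\pi4+\tfrac{3\pi}2z .
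\]
Near $\partial A$ this is a positive multiple of $d\theta_1+\beta$, where $\beta=\tan a\,d\theta_2$. The integral of $\beta$ over the oriented boundary of either component of $\partial Y\setminus\interior A$ is $2\pi>0$. So $\beta$ extends over both components with $d\beta>0$. Thus $\alpha$ extends to a $\theta_1$-invariant positive contact form with $\alpha(\partial_1)>0$ outside $S^1\times A$.

By Remark~\ref{rem:invariant}, applied to the torus $a=\pi$, this contact structure is overtwisted. By the same remark $\alpha$ is homotopic to a form which is positive on $\partial_1$, and hence to $d\theta_1$.

Take a collar of $\partial Y$ with coordinate $t\in[-1,0]$. The part of $S^1\times Y$ lying over $A$ in this collar is $K=T^2\times Q$, where $Q=[0,1]_z\times[-1,0]_t$. Extend the angle $a$, modulo $2\pi$, over the three inner sides of $Q$ with $\cos a>0$. It then has degree $\pm1$ on $\partial Q$. So it extends over the complement of an open disc $D\subset\interior Q$, with $a=\vartheta$ near $\partial D$ for a suitably oriented polar angle $\vartheta$ on $D$.

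In this way $\alpha$ extends to a nowhere vanishing $\theta_1$-invariant form on the complement of $T^2\times D$ in $S^1\times Y$. We can take it equal to $\cos a\,d\theta_1+\sin a\,d\theta_2$ in $K$, positive on $\partial_1$ on the closure of the complement of $K$, and pulled back from the boundary near $t=0$.

On the same domain choose a $\theta_1$-invariant Riemannian metric $k$ which is $T^2$-invariant in $K$. Let it be a product with $d\theta_1^2+d\theta_2^2+d\vartheta^2$ near $T^2\times\partial D$, and of the form $dt^2+e^tk_0$ near $t=0$. For small $\eps$,
\[
g_\eps=k-\eps^{-2}\alpha^2
\]
is Lorentzian, has timelike boundary and satisfies (B1). Moreover $\partial_1$ is timelike on the closure of the complement of $K$, and the $T^2$-orbits in $K\setminus(T^2\times D)$ are timelike. Extend $g_\eps$ over $T^2\times D$ by Lemma~\ref{lem:core}. The time orientation defined by $\alpha$ extends too, since $T^2\times\partial D$ is connected.

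Condition (B2) is vacuous. For (B3), note that $m$ and $P(\partial_1)$ are conserved. They bound $P$ on the closure of the complement of $K$. So $P(\partial_2)$, which is constant during each visit to $K$, is bounded uniformly over all visits. Where the orbits are timelike, $g_\eps^{-1}$ is positive definite on their annihilator, so $m,P(\partial_1),P(\partial_2)$ bound $P$. Hence $P$ is bounded outside $T^2\times D$. Lemma~\ref{lem:core} then bounds it uniformly over all visits to $T^2\times D$.
\end{proof}

\subsection{Saddles}

\begin{defin}[saddle, guide]
A \textit{saddle} is a piece $B$ with a function $\varphi$ whose lowest and highest levels are regular and equal to $\partial_-B$ and $\partial_+B$. We require the critical set of $\varphi$ to be one torus $T$, with a neighborhood $T^2\times D^2_{x,y}$ in which $\varphi=\frac12(x^2-y^2)$ up to a constant.

A \textit{guide} on a saddle consists of a vector field $W$ and a nowhere vanishing $1$-form $\alpha$. We require that $W(\varphi)>0$ off $T$, that $W$ spans the kernel of $d\alpha|_{\ker\alpha}$, and that near $T$
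\begin{equation}\label{eq:model}
W=\partial_2+x\partial_x-y\partial_y,\qquad \alpha=d\theta_1+x\,dy+xy\,d\theta_2 .
\end{equation}
\end{defin}

The model satisfies the other requirements, because $\alpha(W)=0$ and $d\alpha=(dx-x\,d\theta_2)\wedge(dy+y\,d\theta_2)$. For any guide, the flow of $W$ preserves $\ker\alpha$, and $\alpha$ induces contact structures $\xi_\pm$ on $\partial_\pm B$.

\begin{prop}\label{prop:saddle}
A saddle is admissible for the contact structures induced by a guide.
\end{prop}
\begin{proof}
We open the light cones widely around $\ker\alpha$. Light rays then spiral tightly around the flow lines of $W$, and we make their momentum along $W$ increase.

\textit{Step 1: the metric.} Normalize $\varphi|_T=0$, and rescale $W$ so that $W(\varphi)=1$ near $\partial B$. Put $r^2=x^2+y^2$ and $U_j=\{r\le jr_0\}$, with $r_0$ so small that \eqref{eq:model} holds near $U_2$. Choose a vector field $R$ with $\alpha(R)=1$ which equals $\partial_1$ near $U_2$ and is tangent to the levels of $\varphi$ near $\partial B$.

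Choose a Euclidean metric $k$ on $\ker\alpha$ with $k(W,W)=1$, and denote local orthonormal frames by $A_1,A_2,A_3=W$. Near $\partial B$ we require $A_1,A_2$ to be tangent to the levels. Near $U_2$ we take $A_1=\partial_x$ and $A_2=\partial_y-x\partial_1$. Extend $k$ by $k(R,\cdot)=0$ and set
\[
g_\eps=k-\eps^{-2}e^{-2\lambda\varphi}\alpha^2,\qquad g_\eps^{-1}=\sum_i A_i^2-\eps^2e^{2\lambda\varphi}R^2 ,
\]
time-oriented by $R$. We will choose $\lambda>0$ first, and then take $\eps$ small, in particular so that $\eps e^{\lambda\varphi}\le1$. The boundary is timelike, $\varphi$ is a Gaussian coordinate near it, and the two listed conditions of Definition~\ref{def:admissible} hold. It remains to show that $g_\eps$ is a block metric.

Along a geodesic put
\[
E=P(R),\qquad p_i=P(A_i),\qquad q=p_3=P(W),\qquad\rho=\eps e^{\lambda\varphi}|E| .
\]
Then $\sum p_i^2=\rho^2+m$. We only consider segments on which $\rho>0$ and $|m|\le\rho^2$. For fixed $\eps$ these include all $\delta$-null segments once $\delta$ is small. We have $\gamma'=\sum p_iA_i-(\rho^2/E)R$, and \eqref{eq:momentum} reads
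\begin{equation}\label{eq:PZ}
P(Z)'=-\sum_ip_iP([Z,A_i])+\lambda Z(\varphi)\rho^2+\frac{\rho^2}{E}P([Z,R]).
\end{equation}
Below, the constants $c,c_i,C>0$ and those in $O(\cdot)$ depend neither on $\eps$ nor on the geodesic.

\textit{Step 2: global estimates.} The brackets $[W,A_i]$ lie in $\ker\alpha$, and $\rho\le|E|$. So \eqref{eq:PZ} gives $q'\ge(\lambda W(\varphi)-C_0)\rho^2$, where $C_0$ is also independent of $\lambda$. Fix $\lambda$ so that $q'\ge\rho^2$ outside $\interior U_1$. Near $\partial B$ we have $\varphi'=q$, so (B1) follows.

Taking $Z=R$ gives $E'=O(\rho|E|)$, and hence $\rho'=O(\rho^2)$. Introduce the parameter $\tau$ with $d\tau=\rho\,ds$, and put $v=q/\rho$. In the parameter $\tau$ the geodesic has speed $O(1)$, and
\begin{equation}\label{eq:v}
\frac{dv}{d\tau}\ge1-C|v|\qquad\text{outside }\interior U_1 .
\end{equation}

The form $d\varphi-W(\varphi)k(W,\cdot)$ vanishes on $W$. On $\ker\alpha$ it therefore equals $d\alpha(Z,\cdot)$ for some section $Z$ of $\ker\alpha$. Since $\alpha([Z,A_i])=-d\alpha(Z,A_i)$, equation \eqref{eq:PZ} gives
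\[
\big(P(Z)/E\big)'=\sum_ip_i\,d\alpha(Z,A_i)+O(\eps\rho)=\varphi'-W(\varphi)q+O(\eps\rho).
\]
So $\tilde\varphi=\varphi-P(Z)/E$ satisfies, on all of $B$,
\begin{equation}\label{eq:drift}
\tilde\varphi=\varphi+O(\eps),\qquad \frac{d\tilde\varphi}{d\tau}=W(\varphi)\,v+O(\eps).
\end{equation}

\textit{Step 3: near the torus.} Along a segment in $U_2$ the momenta $E$ and $L=P(\partial_2)$ are constant, and
\[
q=L+xp_1-yp_2-xyE .
\]
The field $R$ commutes with the frame, and $[A_1,A_2]=-R$, $[A_1,W]=A_1$, $[A_2,W]=-A_2$. Thus \eqref{eq:PZ} becomes
\begin{gather*}
p_1'=Ep_2-qp_1+\lambda\rho^2x,\qquad p_2'=-Ep_1+qp_2-\lambda\rho^2y,\\
q'=p_1^2-p_2^2+\lambda\rho^2r^2 .
\end{gather*}
The quantity $\tilde q=q+p_1p_2/E$ differs from $q$ by $O(\eps^2|E|)$ and satisfies
\[
\tilde q\,'=\lambda\rho^2\Big(r^2+\frac{xp_2-yp_1}{E}\Big)\ge\lambda\rho^2\,r\,(r-C_1\eps).
\]
So $\tilde q$ increases where $r>C_1\eps$. Where $r\le C_1\eps$ we have $\tilde q=L+O(\eps^2|E|)$. Comparing the first and the last time at which a segment meets this small set, we see that $q$ drops by at most $O(\eps^2|E|)$ along any segment in $U_2$, however long. There $\rho$ is comparable to the constant $\eps|E|$. Hence, for $\tau_1\le\tau_2$ on a segment in $U_2$,
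\begin{equation}\label{eq:loss}
v(\tau_1)\ge0\quad\Longrightarrow\quad v(\tau_2)\ge c\,v(\tau_1)-C\eps .
\end{equation}

\textit{Step 4: ascending geodesics keep ascending.} We claim that for small $\eps$ the following holds, with $c_0>0$ independent of $\eps$.
\begin{itemize}
\item[$(*)$] If at time $\tau_0$ the geodesic is outside $\interior U_2$ and $v\ge0$, then $v>0$ for $\tau>\tau_0$, and $v\ge c_0$ for $\tau\ge\tau_0+1$.
\end{itemize}
Until the geodesic meets $U_1$, inequality \eqref{eq:v} gives $v\ge(1-e^{-C(\tau-\tau_0)})/C$. Crossing $U_2\setminus U_1$ takes a definite amount of $\tau$-time, so $v\ge c_1$ on arrival at $U_1$. By \eqref{eq:loss}, $v\ge c_2$ from then until the geodesic next reaches $\partial U_2$. After that, \eqref{eq:v} keeps $v\ge\min(c_2,1/C)$ until the next arrival at $U_1$. By then the geodesic has crossed $U_2\setminus U_1$ again, so once more $v\ge c_1$. Repeating this argument proves $(*)$.

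A segment starting on $\partial_-B$ has $q\ge0$ initially, and a segment ending on $\partial_-B$ has $q\le0$ finally. So $(*)$ implies (B2).

\textit{Step 5: imprisoned geodesics.} Suppose that $\gamma:[0,b)\to B$ has unbounded velocity, with $b<\infty$. By Lemma~\ref{lem:blowup} we may assume that the estimates above apply, and $\tau\to\infty$ as $s\to b$. If $\gamma$ eventually stayed in $U_2$, then $E$ would be eventually constant and $\gamma'$ would be bounded. So $\gamma$ is outside $U_2$ at arbitrarily late times.

If $v\ge0$ at one of these times, then eventually $v\ge c_0$ by $(*)$. Otherwise we apply $(*)$ to the reversed geodesic, starting at arbitrarily late times, and get $v\le-c_0$ throughout. In either case \eqref{eq:drift} shows that, for one fixed sign, eventually
\[
\pm\frac{d\tilde\varphi}{d\tau}\ge c_0W(\varphi)-C\eps .
\]
Since $W(\varphi)=r^2$ in $U_2$, the right side is at least $\eps$ outside a set $U_*=\{r^2\le C_2\eps\}$. In $U_*$ we have $\tilde\varphi=O(\eps)$. An excursion from $U_*$ which reaches $\partial U_2$ raises $\pm\tilde\varphi$ by at least a positive constant independent of $\eps$. For small $\eps$ such an excursion cannot return to $U_*$. Hence $\gamma$ eventually avoids $U_*$, and $\pm\tilde\varphi\to\infty$. But $\tilde\varphi$ is bounded. This proves (B3).
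\end{proof}

\section{Closed orientable four-manifolds with $\chi=0$ are made of admissible pieces}\label{sec:top}

We first put contact structures on saddles and make the boundary of a sink overtwisted. We then cut $M$ into sources, saddles and sinks in such a way that the contact structures on the two sides of each cut are homotopic as plane fields. In an oriented $4$-manifold, levels and boundaries of pieces are oriented by putting the upward direction first.

\subsection{Contact structures on the pieces}

Let $B$ be a saddle, and let $W$ be a vector field with $W(\varphi)>0$ off $T$ which is given by \eqref{eq:model} near $T$. The stable manifold $W^s\cong T^2\times[-1,1]$ of $T$ meets $\partial_-B$ in two tori. Since $\varphi$ increases, no flow line returns to a small box $\{|x|,|y|\le r_0\}$ after leaving it. So the flow spreads the model hyperplane field over a neighborhood of the stable and unstable manifolds.

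Suppose that a contact structure on $\partial_-B$ agrees, near the two tori, with the one induced by this field. Adding $\R W$ and transporting by the flow gives a hyperplane field off the unstable manifold, which agrees with the spread model near that manifold. We obtain a guide, which we say is obtained by \textit{transport}.

If $B$ is oriented, we replace $y$ by $-y$ if necessary, before choosing $W$, so that the model induces positive contact structures on the levels. Transport preserves positivity.

\begin{lem}\label{lem:guide}
Let $B$ be an oriented saddle. Let $\eta$ be a $1$-form with $\eta\wedge d\varphi\neq0$ off $T$ and $\eta=d\theta_1$ near $T$. Then $B$ has a guide which induces on every boundary component a positive overtwisted contact structure homotopic to $\ker\eta$.
\end{lem}
\begin{proof}
Choose $W$ as above. The form $\eta_0=\eta-\frac{\eta(W)}{W(\varphi)}d\varphi$ equals $d\theta_1$ near $T$ and restricts to $\eta$ on the levels. It is a nowhere vanishing section of the annihilator of $W$, and all homotopies in this proof are through such sections.

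Along $T$ the form $\eta_0$ equals the model form, and $W^s$ deformation retracts onto $T$. By homotopy extension, $\eta_0$ is homotopic to a section $\eta_1$ which defines the spread model near $W^s$. Apply Theorem~\ref{thm:eliashberg}(i) to $\eta_1$ on $\partial_-B$, relative to the two tori, and transport the result. We get a guide $(W,\alpha)$ for which $\xi_-$ is overtwisted on each component of $\partial_-B\setminus W^s$. Every component of $\partial_+B$ contains the image of such a component under the flow, so it is overtwisted too.

By construction $\alpha$ is homotopic to $\eta_1$ over $\partial_-B\cup W^s$. This set is a deformation retract of $B$. So the two sections are homotopic over $B$, and in particular over $\partial_+B$.
\end{proof}

\begin{lem}\label{lem:otsink}
For either orientation, $T^2\times D^2$ can be cut into an admissible saddle and two admissible sinks lying above it, with isotopic plane fields on the two sides of each cut. The plane field on $\partial(T^2\times D^2)$ can be taken to be a positive overtwisted contact structure homotopic to $\ker d\theta_1$.
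\end{lem}
\begin{proof}
The map $\theta_2\mapsto-\theta_2$ reverses orientation and preserves $d\theta_1$. So we may assume that $\xi_*$ is positive on $N=\partial(T^2\times D^2)$. Its defining form is linearly homotopic to $d\vartheta$, and hence homotopic to $d\theta_1$.

In a standard neighborhood of a transverse knot in $(N,\xi_*)$, take a concentric torus with rational characteristic slope. In suitable new angular coordinates it has a neighborhood $T^2\times[-1,1]$ on which $\xi_*$ has the form \eqref{eq:invariant}, with $a'>0$ and $a(0)=0$.

Let $D$ be an open disc in the interior of the rectangle $[-1,1]\times[0,1]$, and put
\[
B=(N\times[0,1])\setminus(T^2\times D),\qquad\partial_-B=N\times\{0\}.
\]
Filling the upper boundary $T^2\times\partial D$ with $T^2\times D$, and $N\times\{1\}$ with the original $T^2\times D^2$, recovers $T^2\times D^2$.

Modify the height function of the rectangle in the interior so that it equals $1$ on $\partial D$ and has a single critical point outside $D$, of index $1$. This makes $B$ a saddle. Choose $W$ to be $T^2$-invariant over the rectangle, and vertical near its two vertical sides and elsewhere. The stable separatrices start at points $z_-<z_+$ of the bottom edge. The interval between them flows to $\partial D$, and the rest of the bottom edge flows to the top edge.

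Let $\xi_-$ equal $\xi_*$ outside $T^2\times[-1,1]$. Inside, let it be $T^2$-invariant, with angle increasing from $a(-1)$ to $a(1)+2\pi$. We choose it to agree with the spread model near $z_-$ and $z_+$, with angles $0$ and $2\pi$ there. This is a full Lutz twist of $\xi_*$. By Remark~\ref{rem:invariant} it is overtwisted and homotopic to $\xi_*$.

Transport $\xi_-$. The angle is constant along flow lines. It therefore runs from $a(-1)$ to $a(1)$ on the top edge, and once around the circle on $\partial D$. By Remark~\ref{rem:invariant} both upper contact structures are isotopic to $\xi_*$, for a suitably oriented polar angle on $D$. Now apply Propositions~\ref{prop:sink} and~\ref{prop:saddle}.
\end{proof}

\subsection{Round handles and a one-form transverse to the gradient}

For the rest of the paper, $M$ is a closed connected oriented $4$-manifold with $\chi(M)=0$. By a \textit{round function} on $M$ we mean a function whose critical set consists of finitely many circles, each with a neighborhood $S^1_\theta\times D^3$ in which the function is $\pm x_1^2\pm x_2^2\pm x_3^2$ up to a constant. Asimov \cite{Asimov} proved that round functions exist. We repeat his argument because we need two additional properties.

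\begin{lem}\label{lem:round}
There is a round function on $M$ whose critical circles are all null-homotopic. The number of circles can be given either parity.
\end{lem}
\begin{proof}
It suffices to decompose $M$ into round handles $S^1\times D^j\times D^{3-j}$ with the corresponding properties.

Suppose that a $1$-handle and a $2$-handle are attached disjointly to a connected level, the latter along a framed knot $K$. Together they form a round $1$-handle, attached along $K$ and a small $0$-framed unknot $U$. To see this, split the circle factor of the round handle into two arcs. This gives a $1$-handle, and a $2$-handle attached along the band sum of $K$ and $U$ over the $1$-handle. Sliding across the disc bounded by $U$ and back over the $1$-handle turns this band sum into $K$. The core of the round handle is homotopic to $U$, so it is null-homotopic. Turning the argument upside down, a $2$-handle and a $3$-handle which are attached disjointly, with connected upper level, form a round $2$-handle with null-homotopic core.

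Take a handle decomposition of $M$ with one $0$-handle and one $4$-handle. Add a cancelling $(1,2)$-pair and a cancelling $(2,3)$-pair. The $0$-handle and the new $1$-handle form a round $0$-handle with null-homotopic core. Dually, the new $3$-handle and the $4$-handle form such a round $3$-handle. As $\chi(M)=0$, the remaining handles can be listed as
\[
h^1_1,\dots,h^1_a,\qquad h^2_1,\dots,h^2_{a+c},\qquad h^3_1,\dots,h^3_c,
\]
where superscripts are indices.

In disjoint small balls which miss all other attaching regions, add cancelling pairs $(t_i^2,t_i^3)$ for $i\le a$ and $(u_j^1,u_j^2)$ for $j\le c$. Attach the handles two at a time, in the order
\[
(h^1_i,t^2_i)_{i\le a},\qquad(h^2_i,t^3_i)_{i\le a},\qquad(u^1_j,h^2_{a+j})_{j\le c},\qquad(u^2_j,h^3_j)_{j\le c}.
\]
The two handles in each pair are attached disjointly, and all levels are connected. So each pair is a round handle with null-homotopic core.

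To change the parity, add three further disjoint cancelling pairs $(u^1,u^2)$, $(v^1,v^2)$, $(t^2,t^3)$, and regroup them into the three round handles $(u^1,t^2)$, $(v^1,u^2)$, $(v^2,t^3)$.
\end{proof}

\begin{lem}\label{lem:eta}
There are a round function $\varphi_0$ and a $1$-form $\eta$ on $M$ such that $\eta\wedge d\varphi_0\ne0$ off the critical circles and $\eta=d\theta$ near each of them.
\end{lem}
\begin{proof}
The signature $\sigma=\sigma(M)$ is even. Take $\varphi_0$ from Lemma~\ref{lem:round} with $n\equiv\sigma/2\bmod2$ critical circles. Replace the neighborhood $S^1\times D^3$ of each circle by $D^2\times S^2$. The circles are null-homotopic, so the result is
\[
M'=M\,\#\,X_1\,\#\cdots\#\,X_n,
\]
where $X_i$ is an $S^2$-bundle over $S^2$ with fibre $F_i=\{0\}\times S^2$; see \cite[Section~5.2]{GS}. We have $\chi(M')=2n$ and $\sigma(M')=\sigma$.

The first Chern class of the ruled surface $X_i$ has value $2$ on $F_i$ and square $8$. Adding even multiples of the dual of $F_i$ gives lifts of $w_2(X_i)$ which have value $2$ on $F_i$ and whose square is any prescribed multiple of $8$. By our choice of $n$,
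\[
2\chi(M')+3\sigma(M')=4n+3\sigma\equiv\sigma\pmod 8 .
\]
So a lift of $w_2(M)$ can be completed to a lift of $w_2(M')$ which satisfies \eqref{eq:wu} and has value $2$ on every $F_i$. Let $J$ be an almost complex structure with this first Chern class.

On $D^2\times S^2\simeq S^2$, almost complex structures inducing the orientation are classified up to homotopy by their first Chern class. So we may assume that $J$ is a product structure on each $D^2\times S^2$. Restrict $J$ to the complement of these sets, which lies in $M$. We may take it orthogonal for a Riemannian metric on $M$ which is the flat product metric on each $S^1\times D^3$.

At a point of $S^1\times D^3$, the orthogonal complex structures inducing the orientation correspond bijectively to the unit vectors $J\partial_\theta\in\R^3$. On $S^1\times\partial D^3$ we have $J\partial_\theta=\pm x/|x|$. The unit gradient of $\varphi_0$ is $Gx/|x|$ for a diagonal matrix $G\in O(3)$. Since $G$ and $-G$ lie in different components of $O(3)$, we can extend $J$ over $S^1\times(D^3\setminus\{0\})$ so that $J\partial_\theta=\pm Gx/|x|$ for small $x$.

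The unit vector field $J\nabla\varphi_0/|\nabla\varphi_0|$ is orthogonal to $\nabla\varphi_0$ and equals $\pm\partial_\theta$ near each circle. Let $\eta$ be its dual form, and reverse $\theta$ where necessary.
\end{proof}

\begin{lem}\label{lem:local}
Any of the functions $\pm x_1^2\pm x_2^2\pm x_3^2$ on $D^3$ can be modified in the interior to a function $f$ for which there are finitely many disjoint handlebodies in $\interior D^3$ with the following properties.
\begin{itemize}
\item On the boundary of each handlebody, $f$ is constant and regular. If $f$ increases inward there, then the handlebody is a solid torus.
\item Outside the handlebodies, the critical set consists of finitely many circles, each with a neighborhood $S^1\times D^2$ in which $f=\frac12(x^2-y^2)$ up to a constant.
\end{itemize}
\end{lem}
\begin{proof}
For a minimum, take a small ball around the origin.

For a maximum, we rebuild a small ball around the origin from its boundary inward. Start with a collar $S^2\times I$ and a disjoint handlebody $Y$ of genus two. Attach $S^1\times D^1\times D^1$ along the equator of the inner sphere and along a standard longitude of the first handle of $Y$. A solid torus attached along a longitudinal annulus does not change a manifold. So the result is the collar with a single $1$-handle attached. Its inner boundary is a torus, which we fill with a solid torus $V$ to recover the ball.

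Choose $f$ increasing inward on the collar, increasing outward across $\partial Y$, of the form $\frac12(x^2-y^2)+\mathrm{const}$ near the core of $S^1\times D^1\times D^1$, and increasing inward across $\partial V$. As for any handle attachment, this can be done with no other critical points outside $Y\cup V$.

In the remaining cases the function is $\pm(\varrho^2-z^2)$ in cylindrical coordinates. Replace it by $\pm(\varrho^2-z^2+\kappa(z)\beta(\varrho))$. Here $\kappa$ is a cutoff function equal to $1$ near $0$. The function $\beta$ is a bump supported near $0$, such that the only critical points of $\varrho^2+\beta(\varrho)$ are a nondegenerate maximum at $0$ and one nondegenerate minimum at some $\varrho>0$. If $\sup|\beta|$ is small, all critical points lie in $z=0$. They form one circle of the required type and a nondegenerate local extremum at the origin. Treat the extremum as above.
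\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{thm:main}
Every closed connected orientable $4$-manifold $M$ with $\chi(M)=0$ admits a time-orientable, geodesically complete Lorentzian metric.
\end{thm}
\begin{proof}
Take $\varphi_0$ and $\eta$ from Lemma~\ref{lem:eta}. Around each critical circle choose a neighborhood $S^1\times D^3$ in which $\eta=d\theta$, and modify $\varphi_0$ there by Lemma~\ref{lem:local}, independently of $\theta$. Call the new function $\varphi$, and put $\theta_1=\theta$.

Each handlebody $Y$ of Lemma~\ref{lem:local} gives a domain $S^1\times Y\subset M$. Call it \textit{low} if $\varphi$ increases outward across its boundary, and \textit{high} otherwise. The high domains are copies of $T^2\times D^2$. Let $M_1$ be the complement of the interiors of all these domains. On $M_1$ the critical set of $\varphi$ consists of tori as in the definition of a saddle. We have $\eta\wedge d\varphi\neq0$ off these tori, and $\eta=d\theta_1$ near them and near $\partial M_1$.

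After a small $\theta$-invariant perturbation, which adds a constant near each torus, the critical values are distinct and differ from the values of $\varphi$ on $\partial M_1$. For each critical torus, take the component containing it of a thin slab between two levels of $\varphi$. These components are disjoint saddles.

Equip the saddles with the guides of Lemma~\ref{lem:guide}, so that they are admissible by Proposition~\ref{prop:saddle}. Apply Proposition~\ref{prop:source} to the low domains and Lemma~\ref{lem:otsink} to the high domains. Every boundary component of a slab or domain now carries a positive overtwisted contact structure homotopic to the restriction of $\ker\eta$.

The rest of $M_1$ contains no critical points. Hence each of its components is a product $N\times[0,1]$ foliated by levels of $\varphi$, and $\eta$ restricts to a nowhere vanishing form on each level. So the contact structures at its two ends are homotopic as plane fields on $N$. By Theorem~\ref{thm:eliashberg}(ii) they are isotopic. Absorb each product into an adjacent piece.

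We have cut $M$ into admissible pieces, with isotopic plane fields on the two sides of every cut. List first the low domains, then the slabs in order of their critical values, then the saddles inside the high domains, and finally the sinks. Proposition~\ref{prop:assembly} now gives the metric.
\end{proof}

\begin{cor}\label{cor:summand}
Every closed connected orientable $4$-manifold $X$ is a connected summand of a closed geodesically complete spacetime. Every finitely presented group is a free factor of the fundamental group of such a spacetime.
\end{cor}
\begin{proof}
Choose $j,l\ge0$ with $\chi(X)+j-2l=0$, and apply Theorem~\ref{thm:main} to $X\,\#\,j\,\mathbb{CP}^2\,\#\,l(S^1\times S^3)$. The second claim follows because every finitely presented group is the fundamental group of some such $X$.
\end{proof}

Orientability is essential to our proof, since a $3$-manifold with a contact structure is orientable. We have also not controlled the homotopy class of the light cones. This leaves two questions in dimension four.

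\begin{question}
Does every closed connected non-orientable $4$-manifold with Euler characteristic zero admit a complete Lorentzian metric?
\end{question}

\begin{question}
Does every homotopy class of Lorentzian metrics on a closed orientable $4$-manifold contain a complete metric?
\end{question}

\end{document}
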